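\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\arabic{enumi})}}

\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}
\newcommand{\bU}{\mathbb U}\newcommand{\bS}{\mathbb S}
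\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}\newcommand{\rd}{\mathrm d}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\ev}{ev}

\title{A Ferrand--Obata Theorem for\\ Parabolic Geometries of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact simply connected manifold carrying a real-analytic Cartan geometry modelled on $G/P$, with $G$ simple and $P$ a maximal parabolic subgroup. We prove that if the automorphism group is non-compact, then either the geometry is flat or some circle of automorphisms acts without fixed points. If the Euler characteristic of $M$ is non-zero, then $M$ must therefore be the universal cover of the flat model.

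This applies to projective, c-projective, quaternionic and octonionic geometry, with no metrisability assumption, and to conformal geometry of every signature. For example, $\mathbb{HP}^n$ is the only compact simply connected quaternionic manifold of dimension $4n\geq 8$ with non-zero Euler characteristic and non-compact automorphism group. The topological hypothesis is necessary: we construct simply connected analytic counterexamples to the pseudo-riemannian Lichnerowicz conjecture in every signature $(p,q)$ with $p,q\geq 3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Among all compact manifolds carrying a given kind of geometric structure, one would like to recognise the flat model by the size of its symmetry group. The prototype is the theorem of Lelong-Ferrand \cite{Fer} and Obata \cite{Ob}: the round sphere is, up to conformal equivalence, the only compact riemannian manifold with non-compact conformal group. Schoen \cite{Sch} proved the same for strictly pseudoconvex CR structures, and Frances \cite{Fr1} for all regular parabolic geometries of real rank one.

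Projective, c-projective and quaternionic geometry have similar theorems, provided that the structure comes from a metric. These are the projective Lichnerowicz--Obata theorem of Matveev \cite{Mat}, the Yano--Obata theorem of Matveev and Rosemann \cite{MR} (see \cite{BMR} for indefinite signature), and the corresponding characterisation of $\mathbb{HP}^n$ among quaternion-K\"ahler manifolds \cite{AM,LeB}. Frost \cite{Fro} explained why these three theories resemble one another, by exhibiting them as \emph{projective parabolic geometries}. This class also contains conformal geometry of each signature and a geometry modelled on the Cayley plane. One may then ask whether the flat models are characterised by a single theorem about the underlying parabolic geometry, in which compatible metrics play no part. For projective structures the non-metric problem is raised in \cite{Ze,Mel2}.

The difficulty is that the Ferrand--Obata theorem is false in higher rank. Frances \cite{Fr2} found non-flat compact conformal manifolds of each signature $(p,q)$ with $p,q\geq2$ whose conformal group is \emph{essential}, meaning that it preserves no metric in the conformal class. Counterexamples are now known for CR structures of mixed signature \cite{CCM} and for many other parabolic geometries \cite{Er,Al}. In the positive direction, D'Ambra \cite{DA} proved that a compact simply connected analytic lorentzian manifold has compact isometry group, and Melnick and Pecastaing \cite{MP} proved the same for the conformal group. Both theorems are specific to lorentzian signature.

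We work under D'Ambra's hypotheses, but allow any flag manifold $G/P$ with $G$ simple and $P$ maximal. Neither regularity nor normality of the Cartan connection is required.

\begin{thm*}
Let $M$ be a compact simply connected manifold with a real-analytic parabolic geometry of type $G/P$, where $G$ is simple and $P$ is maximal. If $\Aut(M)$ is non-compact, then at least one of the following holds:
\begin{enumerate}
\item The geometry is flat, and $M$ is isomorphic to the universal cover of $G/P$.
\item $\Aut(M)$ contains a circle which acts on $M$ without fixed points.
\end{enumerate}
\end{thm*}

The second alternative is obstructed by characteristic numbers, so that we obtain a Ferrand--Obata theorem in every rank.

\begin{cor*}
If in addition $\chi(M)\neq0$, or some Pontryagin number of $M$ is non-zero, then $M$ is isomorphic to the universal cover of $G/P$.
\end{cor*}

This characterises $\bS^{2n}$, $\mathbb{CP}^n$, $\mathbb{HP}^n$ and $\mathbb{OP}^2$ in their respective projective geometries, and $\bS^{2a}\times\bS^{2b}$ in conformal geometry. For quaternionic manifolds analyticity is automatic. In dimension four the condition $\chi(M)\neq0$ is automatic, so the Lichnerowicz conjecture holds for compact simply connected analytic manifolds of signature $(2,2)$. Compact lorentzian manifolds have $\chi(M)=0$, so our result complements that of \cite{MP} and does not contain it. In higher signature the second alternative cannot be removed, even for essential groups.

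\begin{thm*}
For all $p,q\geq3$, the manifold $\bS^3\times\bS^{p+q-3}$ carries a non-flat analytic conformal structure of signature $(p,q)$ with an essential conformal flow.
\end{thm*}

Like \cite{DA} and \cite{MP}, our proof starts from Gromov's theory of rigid structures \cite{Gr} and considers a maximal connected abelian group $A$ of automorphisms, with maximal compact torus $T$. When a volume form is preserved, Poincar\'e recurrence forces almost every $A$-orbit to be a $T$-orbit, and a fixed point of $T$ then makes $A$ compact; compare \cite[\S3.7]{Gr}. A parabolic geometry has no invariant volume, and we replace recurrence with three observations.

The first is that orbits of one-parameter subgroups of $A$ cannot oscillate in $M/T$: each $T$-invariant analytic function has \emph{uniformly} bounded variation along them. This follows from Khovanskii's method \cite{Kh}. Uniformity allows us to apply it to curves which are only limits of orbits.

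The second is that a geometry is flat as soon as all derivatives of its curvature, viewed as tractors, are parallel in a single direction at a single point. This may be regarded as an infinitesimal counterpart of the rigidity which rational curves impose on holomorphic Cartan geometries \cite{BM}.

The third is that a fixed point of $T$ controls the behaviour of $T$ along certain distinguished curves issuing from that point. If $A$ is non-compact, it contains a flow with hyperbolic or unipotent isotropy at such a point. In the hyperbolic case, parallel transport along an unstable curve grows so slowly that the second observation applies. In the unipotent case, a curve of fixed points must accumulate on a $T$-orbit which is both a straight line and the orbit of a rotation, which is absurd.

We do not know whether the corollary remains true for smooth geometries, or when the fundamental group is infinite.

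\paragraph{Overview.} Sections \ref{s:lie} and \ref{s:para} collect background material. Section \ref{s:abelian} proves the non-oscillation theorem. Section \ref{s:zeros} studies zeros of infinitesimal automorphisms and completes the proof of the main theorem. Section \ref{s:ppg} specialises to projective parabolic geometries and constructs the examples.

\paragraph{Notation.} Throughout, $\fg$ is a real simple Lie algebra and $\fp$ is a maximal parabolic subalgebra. We take $G$ to be an open subgroup of $\Aut(\fg)$ and $P$ to be the stabiliser of $\fp$, with $G/P$ connected. A \emph{tensor representation} $\bU$ is a finite direct sum of tensor powers of $\fg\cong\fg^*$. Analytic means real-analytic, and $M$ is connected.

\section{Background from Lie theory}\label{s:lie}

We first recall some facts about elements of a parabolic subalgebra; see \cite{BT,CS} for the structure theory. Every subalgebra containing $\fp$ is parabolic, so $\fp$ is a maximal subalgebra of $\fg$.

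Each $\xi\in\fg$ is a sum of commuting \emph{elliptic}, \emph{hyperbolic} and \emph{nilpotent} parts. The first two act semisimply on tensor representations, with imaginary and real eigenvalues respectively. If $\xi$ lies in $\fp$, or annihilates a given tensor, then so does each of its parts.

\begin{lem}\label{lem:faithful}
A non-zero semisimple element $\xi\in\fp$ acts non-trivially on $\fg/\fp$.
\end{lem}

\begin{proof}
We have $\fg=\ker\ad\xi\oplus\im\ad\xi$, and the first summand normalises the second. Hence the subalgebra generated by $\im\ad\xi$ is a non-zero ideal, which cannot lie in $\fp$.
\end{proof}

A non-zero nilpotent $e\in\fg$ belongs to an $\sltwo$-triple $(e,h,f)$, with $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$. Let $\bU^i$ be the sum of the eigenspaces of $h$ in $\bU$ with eigenvalue at least $i$. This \emph{weight filtration} depends only on $e$, so it is preserved by the centraliser of $e$ in $G$. The representation theory of $\sltwo$ gives
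\begin{equation}\label{eq:weights}
\ker e\subseteq\bU^0,\qquad \ker e\cap\bU^1\subseteq\im e,\qquad [\fg^i,\fg^j]\subseteq\fg^{i+j},
\end{equation}
and $\fg^0$ is a parabolic subalgebra with nilradical $\fg^1$.

\begin{lem}\label{lem:triple}
Let $e\in\fp$ be non-zero and nilpotent. There is an $\sltwo$-triple $(e_2,h,f)$ with $h\in\fp$, defining the same weight filtrations as $e$, such that
\[
e=e_2+e_3+\cdots\quad\text{with}\quad e_i\in\fp,\quad [h,e_i]=ie_i .
\]
If $f\in\fp$, then $e$ itself belongs to an $\sltwo$-triple contained in $\fp$.
\end{lem}

\begin{proof}
Start with any triple $(e,h',f')$. The parabolic subalgebras $\fp$ and $\fg^0$ share a maximal split toral subalgebra of $\fg$. Any two such subalgebras of $\fg^0$ are conjugate under the corresponding parabolic subgroup, which is the product of $\exp\fg^1$ and the centraliser of $h'$. Hence $h:=\Ad(n)h'\in\fp$ for some $n\in\exp\fg^1$. Set $e_2:=\Ad(n)e$ and $f:=\Ad(n)f'$. The filtrations are unchanged and $e-e_2\in\fg^3$. The components of $e$ lie in $\fp$ because $\ad h$ preserves $\fp$.

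If $f\in\fp$, then $\fp$ is an $\sltwo$-module. Thus $\ad e_2$ maps the $i$-eigenspace of $h$ in $\fp$ onto the $(i+2)$-eigenspace for each $i\geq1$. We may therefore remove $e_3,e_4,\ldots$ in turn by conjugating with elements of $\exp(\fp\cap\fg^1)$, so that $e$ is $P$-conjugate to $e_2$.
\end{proof}

\section{Background from parabolic geometry}\label{s:para}

We fix notation for Cartan connections in Subsection \ref{ss:cartan}. In Subsection \ref{ss:analytic} we record the finiteness properties of compact analytic geometries, which are due in substance to Gromov \cite{Gr}.

\subsection{Cartan geometries and tractor calculus}\label{ss:cartan}

A parabolic geometry of type $G/P$ consists of a principal $P$-bundle $\pi:\cG\to M$ and a Cartan connection $\omega\in\Omega^1(\cG,\fg)$; see \cite{CS}. For $\eta\in\fg$ we write $D_\eta$ for differentiation along $\omega^{-1}(\eta)$, and $s\mapsto\exp(b,s\eta)$ for the maximal integral curve of this vector field through $b\in\cG$. Then
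\begin{equation}\label{eq:exp}
\exp(bp,\eta)=\exp(b,\Ad(p)\eta)\,p\qquad(p\in P),
\end{equation}
where each side is defined whenever the other is.

The curvature $\rd\omega+\frac12[\omega\wedge\omega]$ is encoded by a $P$-equivariant function $\kappa:\cG\to\Lambda^2\fg^*\otimes\fg$ with $\kappa(\fp,\cdot)=0$. In particular
\begin{equation}\label{eq:comm}
[D_\xi,D_\eta]=D_{[\xi,\eta]}\qquad(\xi\in\fp,\ \eta\in\fg).
\end{equation}
The geometry is \emph{flat} if $\kappa=0$. If $M$ is flat, compact and simply connected, then the developing map $M\to G/P$ is a covering.

A $P$-equivariant function $F:\cG\to\bU$ is a section of the tractor bundle $\cG\times_P\bU$. Its iterated derivatives $D^kF(\zeta_1,\ldots,\zeta_k):=D_{\zeta_1}\cdots D_{\zeta_k}F$ are again $P$-equivariant. For any function $F:\cG\to\bU$ we set
\[
\nabla_\eta F:=D_\eta F+\eta\cdot F .
\]
On equivariant functions this vanishes for $\eta\in\fp$ and defines the tractor connection. Along the curve $\exp(b,s\eta)$, the parallel sections are those of the form $s\mapsto\exp(-s\eta)\cdot v$ with $v\in\bU$.

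The automorphisms of $(\cG,\omega)$ form a Lie group $\Aut(M)$, which acts freely on $\cG$. When $M$ is compact, its Lie algebra $\aut(M)$ consists of all $P$-invariant vector fields $X$ on $\cG$ which preserve $\omega$. We use the same symbols for $X$ and its flow $\Fl^X_t$ on $\cG$ and on $M$. Such an $X$ commutes with each $D_\eta$, so the definition of curvature gives
\begin{equation}\label{eq:transport}
D_\eta\,\omega(X)=[\omega(X),\eta]+\kappa(\eta,\omega(X)).
\end{equation}
Moreover $X$ vanishes at $\pi(b)$ if and only if $\xi:=\omega_b(X)\in\fp$. In this case $\Fl^X_t(b)=b\exp(t\xi)$, and \eqref{eq:exp} yields
\begin{equation}\label{eq:flow}
\Fl^X_t\bigl(\exp(b,\eta)\bigr)=\exp\bigl(b,\Ad(\exp t\xi)\eta\bigr)\exp(t\xi).
\end{equation}
This formula is the standard tool for studying a flow near a zero \cite{NO,FM,CM}.

\subsection{Automorphisms of analytic geometries}\label{ss:analytic}

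From now until the end of Section \ref{s:zeros}, $M$ is compact and simply connected, and the geometry is analytic. By \eqref{eq:transport}, infinitesimal automorphisms are then analytic. We quote the following result. The local statement is Gromov's Frobenius theorem, in the form given for Cartan geometries by Melnick \cite{Mel1}, and the passage from local to global vector fields is due to Amores \cite{Am}.

\begin{thm}\label{thm:frobenius}
If $b\in\cG$ and $\eta\in\fg$ satisfy $(D_\eta D^k\kappa)(b)=0$ for all $k\geq0$, then there is an $X\in\aut(M)$ with $\omega_b(X)=\eta$. \qed
\end{thm}

We shall also use Grauert's theorem \cite{Gra} that smooth sections of analytic vector bundles over a compact manifold can be approximated by analytic sections.

\begin{prop}\label{prop:Phi}
Let $\fa\subseteq\aut(M)$ be a subspace, and let $C$ be the identity component of its centraliser in $\Aut(M)$. There is an analytic $P$-equivariant map $\Phi:\cG\to\bU$ of constant rank such that the connected components of the level sets of $\Phi$ are the $C$-orbits. If $\fa=0$, then $\Phi$ is $\Aut(M)$-invariant.
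\end{prop}

\begin{proof}
Let $X_1,\ldots,X_l$ span $\fa$ and set $F:=(\kappa,\omega(X_1),\ldots,\omega(X_l))$. For each $k$, the condition $(D_\eta D^kF)(b)=0$ on $(b,[\eta])$ is given by the vanishing of an analytic function on the compact manifold $\cG\times_P\mathbb P(\fg)$. The ring of analytic functions on a compact manifold is noetherian \cite{Fri}. Hence there is an $r$ such that the conditions with $k\leq r$ imply all the others. Set $\Phi:=(F,DF,\ldots,D^rF)$, which is $C$-invariant.

Suppose that $(D_\eta\Phi)(b)=0$. Theorem \ref{thm:frobenius} provides $X\in\aut(M)$ with $\omega_b(X)=\eta$. All derivatives of the equivariant analytic function $XF$ vanish at $b$, so $XF=0$. In particular $\omega([X,X_i])=X\omega(X_i)=0$. Therefore $\ker\rd\Phi$ is everywhere the tangent space to the $C$-orbit. Since $C$ acts freely, the result follows.
\end{proof}

\begin{defn}
A function on $\cG$ is \emph{polynomial} if it is a component of an analytic $P$-equivariant map from $\cG$ to a tensor representation. We denote the algebra of polynomial functions by $\cR$.
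\end{defn}

This algebra contains the analytic functions on $M$, and is preserved by $\aut(M)$.

\begin{lem}\label{lem:poly}
Let $T\leq\Aut(M)$ be a compact torus.
\begin{enumerate}
\item For $u_1,\ldots,u_l\in\cR$, the number of connected components of a level set of $(u_1,\ldots,u_l)$ is bounded independently of the level.
\item $\cR$ contains a non-negative proper $T$-invariant function $\rho$.
\item The $T$-invariant analytic functions on $M$ separate $T$-orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Cover $M$ by finitely many closed coordinate balls $B$, near each of which $\cG$ is analytically trivial. The group $P$ is semialgebraic, and on $B\times P$ each $u_i$ is a polynomial in the entries of $p^{-1}$, with coefficients analytic near $B$. Hence $(u_1,\ldots,u_l)$ is globally subanalytic on $B\times P$. The fibres of such a map have a uniformly bounded number of components \cite{vDM}.

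(2) Choose analytic sections $s_i$ of $\cG\times_P\fg$ spanning every fibre, and a euclidean norm on $\fg$. Since $P$ is closed in $\operatorname{End}(\fg)$, the function $\sum_i|s_i|^2$ is proper on $\cG$. Its average over $T$ is also proper, and is a component of the average of $\sum_is_i\otimes s_i$.

(3) Approximate a smooth function which equals $0$ on one orbit and $1$ on the other by an analytic function, and average over $T$.
\end{proof}

\begin{cor}[Gromov]\label{cor:components}
$\Aut(M)$ has finitely many connected components.
\end{cor}

\begin{proof}
Take $\fa=0$ in Proposition \ref{prop:Phi}. Since $\Aut(M)$ acts freely, its components inject into the set of components of a level set of $\Phi$. This set is finite by Lemma \ref{lem:poly}(1).
\end{proof}

\section{Abelian groups of automorphisms}\label{s:abelian}

Fix a maximal abelian subalgebra $\fa\leq\aut(M)$. The corresponding connected subgroup $A$ is the identity component of the centraliser of $\fa$. In particular it is closed, and $A=T\times V$ with $T$ a compact torus and $V\cong\bR^k$. We write $\ft$ for the Lie algebra of $T$. Let $\Phi$ be the map given by Proposition \ref{prop:Phi}. Each $A$-orbit in $\cG$ is then a closed embedded copy of $A$, which is open in a level set of $\Phi$.

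Thus the $A$-orbits form a subanalytic family. The orbits of a one-parameter subgroup need not be subanalytic, but modulo $T$ they still satisfy a uniform finiteness property.

\begin{thm}\label{thm:variation}
Let $X\in\fa$, and let $u$ be a $T$-invariant analytic function on $M$. Then the total variation of $t\mapsto u(\Fl^X_t(x))$ over $\bR$ is bounded independently of $x\in M$.
\end{thm}

\begin{proof}
We use the Rolle-type induction of Khovanskii \cite{Kh}. Since $u$ is $T$-invariant, we may assume that $X=X_1$ is the first member of a basis $X_1,\ldots,X_k$ of the Lie algebra of $V$. Let $\cR^T$ be the algebra of $T$-invariant polynomial functions, which is preserved by each $X_i$. Given $b\in\cG$, we regard elements of $\cR^T$ as functions on $\bR^j$, for $j\leq k$, by composing with
\[
(t_1,\ldots,t_j)\longmapsto\exp(t_1X_1+\cdots+t_jX_j)\,b .
\]
A solution of $j$ equations on $\bR^j$ is \emph{non-degenerate} if the jacobian is non-zero there. We prove the following statement by downward induction on $j$.

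\begin{quote}
For each $\mathbf u=(u_1,\ldots,u_j)$ with $u_i\in\cR^T$, there is a number $N(\mathbf u)$ such that, for all $b\in\cG$ and $a\in\bR^j$, the equation $\mathbf u=a$ has at most $N(\mathbf u)$ non-degenerate solutions in $\bR^j$.
\end{quote}

For $j=k$, each non-degenerate solution determines a $T$-orbit in $A\,b$ which is a connected component of $\{\Phi=\Phi(b),\ \mathbf u=a\}$. Distinct solutions give distinct components, so Lemma \ref{lem:poly}(1) supplies the bound.

Now let $j<k$, and suppose we are given $n$ non-degenerate solutions in $\bR^j$. They persist under small changes of $a$. By Sard's theorem we may therefore assume that $a$ is a regular value of $\mathbf u:\bR^{j+1}\to\bR^j$. The level set $\Gamma$ is then a closed one-dimensional submanifold of $\bR^{j+1}$. It meets the hyperplane $t_{j+1}=0$ transversally at our $n$ points, which we call \emph{marked}. The cofactors of the jacobian matrix of $\mathbf u$ give a nowhere-vanishing tangent field on $\Gamma$, whose last component is, up to a fixed sign,
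\[
J:=\det(X_iu_l)_{1\leq i,l\leq j}\in\cR^T .
\]

Let $n'$ be the number of non-compact components of $\Gamma$ which contain a marked point. The proper function $\rho$ takes every sufficiently large value on each of them. Choosing a large regular value of $\rho|_\Gamma$ gives $n'\leq N(\mathbf u,\rho)$.

The marked points bound $n-n'$ arcs of $\Gamma$ with disjoint interiors, where a circle with a single marked point counts as one arc. On each arc $t_{j+1}$ is non-constant and vanishes at both ends, so $J$ takes both signs in its interior. A sufficiently small regular value of $J|_\Gamma$ is therefore attained inside every arc, giving $n-n'\leq N(\mathbf u,J)$. Hence $n\leq N(\mathbf u,\rho)+N(\mathbf u,J)$, which completes the induction.

For $j=1$, it follows that along any orbit of $X$ the function $u$ takes almost every value at most $N(u)$ times. By the area formula, its total variation is at most $N(u)(\max u-\min u)$.
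\end{proof}

\begin{cor}\label{cor:limit}
With notation as above:
\begin{enumerate}
\item For $X\in\fa$ and $x\in M$, the limit points of $\Fl^X_t(x)$ as $t\to\infty$ lie in a single $T$-orbit. Along this orbit $X$ agrees with an element of $\ft$.
\item If $T$ has a fixed point in $M$, then so does $A$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Each $T$-invariant analytic function converges along $\Fl^X_t(x)$. By Lemma \ref{lem:poly}(3), the limit set therefore lies in the orbit $Ty$ of any limit point $y$. The limit set is invariant under the flow, so $X(y)=Y(y)$ for some $Y\in\ft$. As $A$ is abelian, $X=Y$ along $Ty$.

(2) Suppose that the common zero set of $\ft$ and $X_1,\ldots,X_{j-1}$ is non-empty. It is compact and $A$-invariant, so by (1) it contains a zero of $X_j$. The claim follows by induction.
\end{proof}

\section{Zeros of infinitesimal automorphisms}\label{s:zeros}

We assume in Subsections \ref{ss:criterion}--\ref{ss:nilpotent} that the geometry is \emph{not flat}. After deriving an algebraic consequence of this in Subsection \ref{ss:criterion}, we exclude hyperbolic isotropy at a fixed point of $A$ in Subsection \ref{ss:hyperbolic}, and nilpotent isotropy in Subsection \ref{ss:nilpotent}. The main theorem is deduced in Subsection \ref{ss:main}.

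\subsection{Directions in which the curvature is parallel}\label{ss:criterion}

Let $\cM\subseteq\cR$ be the span of the components of all the $D^k\kappa$, for $k\geq0$. It is preserved by every $D_\eta$, and its elements are $\Aut(M)$-invariant. Since $\kappa$ is analytic, equivariant and not identically zero, evaluation at any $b\in\cG$ is a non-zero linear functional $\ev_b$ on $\cM$. We apply functionals to vector-valued functions componentwise.

\begin{lem}\label{lem:criterion}
Let $\ve$ be a non-zero linear functional on $\cM$. If $\xi\in\fg$ satisfies $\ve(\nabla_\xi D^k\kappa)=0$ for all $k\geq0$, then $\xi\in\fp$.
\end{lem}

\begin{proof}
Write $K_k:=\ve(D^k\kappa)\in(\fg^*)^{\otimes k}\otimes\Lambda^2\fg^*\otimes\fg$, and define
\[
\fm:=\{\eta\in\fg\mid K_k(\zeta_1,\ldots,\zeta_k;\eta,\zeta)=0\text{ for all }k\text{ and all }\zeta_1,\ldots,\zeta_k,\zeta\in\fg\}.
\]
Then $\fp\subseteq\fm$, while $\fm\neq\fg$ because $\ve\neq0$. Let $\eta\in\fm$. For $\sigma\in\fp$, equivariance of $\kappa$ gives
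\[
\kappa([\sigma,\eta],\zeta)=D_\sigma\kappa(\eta,\zeta)+[\sigma,\kappa(\eta,\zeta)]-\kappa(\eta,[\sigma,\zeta]).
\]
Applying $\ve\circ D_{\zeta_1}\cdots D_{\zeta_k}$ annihilates the right-hand side, so $[\sigma,\eta]\in\fm$.

The hypothesis on $\xi$ says that $\xi\cdot K_k=-K_{k+1}(\xi,\ldots)$. Evaluate both sides on $(\zeta_1,\ldots,\zeta_k;\eta,\zeta)$. Every term vanishes by the definition of $\fm$, except possibly $K_k(\zeta_1,\ldots,\zeta_k;[\xi,\eta],\zeta)$, which must then vanish as well. Thus $[\xi,\eta]\in\fm$.

If $\xi\notin\fp$, then $\fp$ and $\xi$ generate $\fg$. This makes $\fm$ a non-zero proper ideal, contradicting the simplicity of $\fg$.
\end{proof}

\subsection{Hyperbolic zeros}\label{ss:hyperbolic}

\begin{prop}\label{prop:hyperbolic}
Suppose that $A$ fixes $\pi(b)$. Then $\omega_b(\fa)$ contains no non-zero hyperbolic element.
\end{prop}

\begin{proof}
Suppose that $h=\omega_b(X)$ is non-zero and hyperbolic. By Lemma \ref{lem:faithful}, after changing the sign of $X$ if necessary, there is a $\xi\notin\fp$ with $[h,\xi]=\lambda\xi$ and $\lambda>0$. We rescale $X$ so that $\lambda=1$. By \eqref{eq:flow}, the curve $b(s):=\exp(b,s\xi)$ is defined for all $s$ and satisfies
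\[
\Fl^X_t(b(s))=b(e^ts)\exp(th).
\]
Its projection $\gamma(s)$, for $s>0$, is therefore an orbit of $X$ issuing from $\pi(b)$.

Fix $k$, let $F:=D^k\kappa$ take values in $\bU$, and set
\[
\psi(s):=\exp(s\xi)\cdot F(b(s)),\qquad\text{so that}\qquad\psi'(0)=(\nabla_\xi F)(b).
\]
Invariance and equivariance of $F$ give $\psi(e^ts)=\exp(th)\cdot\psi(s)$. Thus $\psi'(0)$ lies in the $1$-eigenspace of $h$, and the component of $\psi(s)$ in this eigenspace equals $s\psi'(0)$ for $s>0$. We claim that
\begin{equation}\label{eq:growth}
|\psi(s)|=O(s^{1/2})\qquad\text{as }s\to\infty .
\end{equation}
This implies $\psi'(0)=0$ for every $k$, contradicting Lemma \ref{lem:criterion} for $\ve=\ev_b$.

To prove \eqref{eq:growth}, give $\cG\times_P\bU$ a $T$-invariant fibre metric. The section $F$ is bounded, and $\psi(s)$ is obtained by parallel transport of its value at $\gamma(s)$ back along $\gamma$. Let $\Pi_\tau(x)$ denote parallel transport from $\Fl^X_\tau(x)$ back to $x$ along the orbit of $X$.

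By Corollary \ref{cor:limit}(1), $\gamma(s)$ approaches an orbit $Ty$ along which $X$ agrees with some $Y\in\ft$. The characteristic polynomial of $\omega(Y)$ acting on $\bU$ is a continuous $A$-invariant function on $M$. It is constant along $\gamma$, so it takes the same value on $Ty$ as at $\pi(b)$. At $\pi(b)$ its roots are imaginary, because $T$ is compact and fixes this point. Hence $\omega_c(Y)$ has imaginary eigenvalues for every $c\in\cG$ lying over $Ty$.

In the frames $\Fl^Y_\tau(c)$, the fibre metric is constant and $\Pi_\tau$ is given by $\exp(\tau\omega_c(Y))$. Thus $\|\Pi_\tau\|$ grows at most polynomially in $\tau$ on $Ty$. Fix $\tau>0$ such that $\|\Pi_\tau\|<e^{\tau/2}$ on $Ty$. By continuity this holds on a neighbourhood of $Ty$, which contains $\gamma(e^t)$ for all large $t$. Composing these estimates gives $|\psi(e^t)|=O(e^{t/2})$, which is \eqref{eq:growth}.
\end{proof}

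\subsection{Nilpotent zeros}\label{ss:nilpotent}

We first show that a nilpotent zero is linear in suitable normal coordinates. Local results of this kind, for particular geometries or for zeros of higher order, may be found in \cite{NO,FM,CM,MN,KT}.

\begin{lem}\label{lem:linear}
Let $X\in\aut(M)$, and suppose that $e=\omega_b(X)$ is a non-zero nilpotent element of $\fp$. Then $e$ belongs to an $\sltwo$-triple contained in $\fp$.
\end{lem}

\begin{proof}
Take $(e_2,h,f)$ as in Lemma \ref{lem:triple}; it suffices to show that $f\in\fp$. For $F=D^k\kappa$ and $\sigma\in\fp$ we have $D_\sigma F=-\sigma\cdot F$. Hence
\[
\cM=\bigoplus_i\cM_i,\qquad\cM_i:=\ker(D_h+i),
\]
where $\cM_i$ is spanned by the components of the various $F$ in the $i$-eigenspaces of $h$. Moreover $D_{e_l}\cM_i\subseteq\cM_{i-l}$.

Since $X$ annihilates $\cM$, we have $\ev_b\circ D_e=0$ on $\cM$. In particular $e\cdot F(b)=0$, so by \eqref{eq:weights} the functional $\ev_b$ vanishes on $\cM_i$ for $i<0$. Let $j$ be minimal such that $\ev_b$ is non-zero on $\cM_j$. Define $\ve$ to be $\ev_b$ on $\cM_j$ and zero on the other summands. For $u\in\cM_{j+2}$, minimality of $j$ gives
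\[
0=\ev_b(D_eu)=\ev_b(D_{e_2}u).
\]
Therefore $\ve\circ D_{e_2}=0$ on all of $\cM$.

As $e_2,h\in\fp$, equation \eqref{eq:comm} shows that $\nabla_{e_2},\nabla_h,\nabla_f$ define a representation of $\sltwo$ on $\bU$-valued functions. The first two operators annihilate $F$, so that
\[
\nabla_{e_2}\nabla_f^{\,l+1}F=-l(l+1)\nabla_f^{\,l}F .
\]
Applying $\ve$ gives $e_2\cdot\ve(\nabla_f^{\,l+1}F)=-l(l+1)\,\ve(\nabla_f^{\,l}F)$. Thus $\ve(\nabla_fF)$ lies in the image of every power of the nilpotent operator $e_2$, and so vanishes. Lemma \ref{lem:criterion} now gives $f\in\fp$.
\end{proof}

\begin{cor}\label{cor:frames}
With $X$ and $e$ as above, let $\cZ:=\{c\in\cG\mid\omega_c(X)=e\}$.
\begin{enumerate}
\item If $c\in\cZ$ and $[e,\eta]=0$, then $\exp(c,\eta)\in\cZ$ whenever it is defined.
\item There is a compact set $K\subseteq\cZ$ with $\pi(K)=\pi(\cZ)$.
\end{enumerate}
\end{cor}

\begin{proof}
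Part (1) follows by differentiating \eqref{eq:flow} in $t$.

For (2), let $\pi(c)$ lie in the closure of $\pi(\cZ)$. Then $e':=\omega_c(X)$ is a nilpotent element of $\fp$, and it is non-zero because $\Aut(M)$ acts freely. By Lemma \ref{lem:linear}, there is an $\ad e'$-invariant complement $\fn$ to $\fp$. In the chart $\fn\ni\eta\mapsto\pi(\exp(c,\eta))$, the flow of $X$ is $\Ad(\exp te')$ by \eqref{eq:flow}. The zeros of $X$ near $\pi(c)$ therefore correspond to small $\eta\in\fn$ with $[e',\eta]=0$, and $\omega(X)=e'$ at the frames $\exp(c,\eta)$.

Some of these zeros lie in $\pi(\cZ)$, so $e'$ is $P$-conjugate to $e$, and we may choose $c\in\cZ$. Hence $\pi(\cZ)$ is closed, and each of its points has a neighbourhood in $\pi(\cZ)$ which is the image of a compact subset of $\cZ$. Finitely many such neighbourhoods cover $\pi(\cZ)$.
\end{proof}

\begin{prop}\label{prop:nilpotent}
Suppose that $A$ fixes $\pi(b)$. Then $\omega_b(\fa)$ contains no non-zero nilpotent element.
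\end{prop}

\begin{proof}
Suppose that $e=\omega_b(X)$ is non-zero and nilpotent, and let $\cZ$ and $K$ be as in Corollary \ref{cor:frames}. Choose a triple $(e,h,f)$ in $\fp$, and let $m$ be the largest eigenvalue of $h$ on $\fg/\fp$. Then $m\geq1$ by Lemma \ref{lem:faithful}, so that $\fg^{2m}\subseteq\fg^{m+1}\subseteq\fp$. At points of $\cZ$ the curvature is annihilated by $e$, so \eqref{eq:weights} gives
\begin{equation}\label{eq:deep}
[\fg^m,\fg^m]\subseteq\fg^m\cap\fp,\qquad\kappa(\fg^m,\fg^m)\subseteq\fg^m\cap\fp\quad\text{on }\cZ .
\end{equation}
Let $E:=\fg^m/(\fg^m\cap\fp)$, regarded as a subspace of $\fg/\fp$. Since $\fp$ has an $\sltwo$-invariant complement with highest weight $m$, the space $\fg^m\cap\ker\ad e$ maps onto $E$.

The isotropy action at $b$ identifies $T$ with a compact torus in $P$ centralising $e$. We may therefore choose a $T$-invariant subspace $W\subseteq\fg^m\cap\ker\ad e$ which maps isomorphically onto $E$. Let $W_0\subseteq W$ be $T$-irreducible, and take $0\neq\xi\in W_0$. Consider the maximal curve
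\[
b(s):=\exp(b,s\xi)\in\cZ,\qquad\gamma(s):=\pi(b(s)),\qquad0\leq s<s_+\leq\infty .
\]

\smallskip\noindent
\emph{Step 1: $T$-invariant analytic functions converge along $\gamma$.} By \eqref{eq:weights} we can write $\xi=[e,\zeta]$. Then $\Ad(\exp te)\zeta=\zeta+t\xi$, so \eqref{eq:flow} gives
\[
\Fl^X_{s/\delta}\bigl(\pi(\exp(b,\delta\zeta))\bigr)=\pi\bigl(\exp(b,s\xi+\delta\zeta)\bigr)\longrightarrow\gamma(s)\qquad\text{as }\delta\downarrow0 .
\]
Thus $\gamma$ is a pointwise limit of reparametrised orbits of $X$. The bound of Theorem \ref{thm:variation} is uniform, so it passes to the limit. Every $T$-invariant analytic function therefore has finite variation along $\gamma$, and converges as $s\to s_+$.

\smallskip\noindent
\emph{Step 2: a limit curve.} Choose $s_i\to s_+$ and write $b(s_i)=c_ip_i$ with $c_i\in K$ and $p_i\in P$. Each $p_i$ centralises $e$, so $\Ad(p_i)\xi\in\fg^m\smallsetminus\fp$. Fix a norm on $W$. There are $\tau_i>0$ and unit vectors $\eta_i\in W$ with
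\[
\xi_i:=\tau_i\Ad(p_i)\xi\equiv\eta_i\mod\fg^m\cap\fp .
\]
Passing to a subsequence, we have $c_i\to c\in K$ and $\eta_i\to\eta\in W\smallsetminus\{0\}$. By compactness there is an $r>0$ such that all the curves $\exp(c_i,s\eta_i)$ and their limit are defined for $0\leq s\leq r$.

By \eqref{eq:deep}, $\fg^m\cap\fp$ is an ideal of $\fg^m$ with abelian quotient. Hence $q_i(s):=\exp(-s\eta_i)\exp(s\xi_i)$ lies in $P$. The Cartan connection takes the constant value $\xi_i$ on the velocity of the curve $\exp(c_i,s\eta_i)\,q_i(s)$, so this curve equals $\exp(c_i,s\xi_i)$. By \eqref{eq:exp} and maximality of $s_+$, it follows that $s_i+\tau_ir<s_+$ and
\[
\gamma(s_i+\tau_is)=\pi(\exp(c_i,s\eta_i))\longrightarrow\gamma_\infty(s):=\pi(\exp(c,s\eta))\qquad(0\leq s\leq r).
\]
The curve $\gamma_\infty$ is immersed, because $\eta\notin\fp$. By Step 1 and Lemma \ref{lem:poly}(3), it lies in a single $T$-orbit.

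The kernel of the action of $T$ on $W_0$ fixes $\gamma$ pointwise by \eqref{eq:flow}, and hence fixes $\gamma_\infty$. If this kernel were all of $T$, then $\gamma_\infty$ would be constant. So $W_0$ is a plane on which $T$ acts by rotations, and there is a $Y\in\ft$ with $(\ad\omega_b(Y))^2=-1$ on $W_0$. The $T$-orbit containing $\gamma_\infty$ is an orbit of $Y$. Therefore $Y$ is non-zero along $\gamma_\infty$ and tangent to it.

\smallskip\noindent
\emph{Step 3: $Y$ cannot be tangent to $\gamma_\infty$.} Let $\fs:=(\fg^0\cap\fp)+\fg^m$. For $\sigma\in\fs$, the class $\bar\sigma:=\sigma\bmod\fp$ lies in $E$. By \eqref{eq:deep}, $\ad\sigma$ induces an endomorphism $B_\sigma$ of $E$, which depends only on $\sigma$ modulo $\fg^m$.

Let $c'\in\cZ$ and $\eta'\in W$, and let $\sigma(s)$ be the value of $\omega(Y)$ at $\exp(c',s\eta')$. By \eqref{eq:transport} it solves the linear equation
\[
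\dot\sigma=[\sigma,\eta']+\kappa(\eta',\sigma).
\]
For $\sigma\in\fs$, the first term on the right lies in $\fg^m$, and the second lies in $\fg^m\cap\fp$ by \eqref{eq:deep}. If $\sigma(0)\in\fs$, it follows that $\sigma(s)\in\sigma(0)+\fg^m$ and
\begin{equation}\label{eq:affine}
B_{\sigma(s)}=B_{\sigma(0)},\qquad\bar\sigma(s)=\bar\sigma(0)+sB_{\sigma(0)}\bar\eta' .
\end{equation}

We apply this first along $b(s)$. Here $\sigma(0)=\omega_b(Y)$ lies in $\fp\cap\ker\ad e\subseteq\fs$, so that $\bar\sigma(s)=sB_{\sigma(0)}\bar\xi$ lies in the image of $W_0$. Consequently $\sigma=\omega_{b(s)}(Y)$ satisfies
\begin{equation}\label{eq:rotation}
\sigma\in\fs\qquad\text{and}\qquad B_\sigma^2\,\bar\sigma=-\bar\sigma .
\end{equation}
This condition is closed, and is invariant under the centraliser of $e$ in $P$. It therefore holds at each $c_i$, and hence at $c$.

We now apply \eqref{eq:affine} along $\exp(c,s\eta)$. By Step 2, $\bar\sigma(s)$ is a non-zero multiple of $\bar\eta$ for all $s\in[0,r]$. Then $\bar\eta$, and so $\bar\sigma(0)$, is an eigenvector of $B_{\sigma(0)}$ with real eigenvalue. This contradicts \eqref{eq:rotation}.
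\end{proof}

\subsection{The main theorem}\label{ss:main}

We can now prove the theorem from the introduction, in a slightly stronger form.

\begin{thm}\label{thm:main}
Let $M$ be a compact simply connected manifold with a non-flat analytic parabolic geometry of type $G/P$, where $G$ is simple and $P$ is maximal. Then every flow of automorphisms which is not relatively compact in $\Aut(M)$ commutes with a circle of automorphisms acting without fixed points. Such a flow exists whenever $\Aut(M)$ is non-compact.
\end{thm}

\begin{proof}
Choose a maximal abelian subalgebra $\fa$ containing the generator of the flow. Then $A=T\times V$ is non-compact.

Suppose that $T$ has a fixed point. By Corollary \ref{cor:limit}(2), $A$ fixes some point $\pi(b)$. By Proposition \ref{prop:Phi}, the abelian subalgebra $\omega_b(\fa)\subseteq\fp$ is the annihilator of $\Phi(b)$ in $\fp$. It therefore contains the hyperbolic and nilpotent parts of each of its elements. These vanish by Propositions \ref{prop:hyperbolic} and \ref{prop:nilpotent}, so $\omega_b(\fa)$ consists of commuting elliptic elements. Then the closed orbit $A\,b=b\exp\omega_b(\fa)$ is compact, which is impossible because it is diffeomorphic to $A$.

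Thus $T$ has no fixed point. Its action on the compact manifold $M$ has finitely many isotropy algebras, all of them proper in $\ft$. A circle in $T$ whose Lie algebra lies in none of them acts without fixed points.

Finally, if $\Aut(M)$ is non-compact, then so is its identity component by Corollary \ref{cor:components}. A non-compact connected Lie group contains a closed subgroup isomorphic to $\bR$.
\end{proof}

\begin{cor}\label{cor:FO}
Let $M$ be compact with finite fundamental group, and let $M$ carry an analytic parabolic geometry of type $G/P$, where $G$ is simple and $P$ is maximal. Suppose that $\chi(M)\neq0$, or that the universal cover $\widetilde M$ has a non-zero Pontryagin number. Then either $\Aut(M)$ is compact, or $\widetilde M$ is isomorphic to the universal cover of $G/P$.
\end{cor}

\begin{proof}
The lifts of automorphisms of $M$ form a closed subgroup of $\Aut(\widetilde M)$ which maps onto $\Aut(M)$. So if $\Aut(M)$ is non-compact, then so is $\Aut(\widetilde M)$. A circle action without fixed points would force the Euler characteristic and all Pontryagin numbers of $\widetilde M$ to vanish \cite{Bo}. Hence $\widetilde M$ is flat by Theorem \ref{thm:main}, and its developing map is a covering.
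\end{proof}

\section{Projective parabolic geometries}\label{s:ppg}

We spell out the consequences for the geometries of \cite{Fro} in Subsection \ref{ss:models}. In Subsection \ref{ss:examples} we show that the topological hypothesis cannot be omitted.

\subsection{Characterisation of the flat models}\label{ss:models}

In Frost's classification \cite[\S7.3]{Fro}, every irreducible projective parabolic geometry has $\fg$ simple and $\fp$ maximal, with the exception of the one modelled on $\mathbb{RP}^n\times\mathbb{RP}^n$. The underlying structures listed below determine their normal Cartan connections functorially \cite{CS}, and analytic structures give analytic connections. Corollary \ref{cor:FO} therefore yields the following.

\begin{cor}\label{cor:ppg}
Let $M$ be a compact simply connected manifold with $\chi(M)\neq0$, carrying an analytic structure of one of the types below. If its automorphism group is non-compact, then $M$ is isomorphic to the manifold indicated, with its standard structure.
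\begin{center}\normalfont
\begin{tabular}{|l|l|}\hline
Structure & $M$\\\hline
Projective, of dimension $n\geq2$ & $\bS^n$, with $n$ even\\
Almost c-projective, of dimension $2n\geq4$ & $\mathbb{CP}^n$\\
Almost quaternionic, of dimension $4n\geq8$ & $\mathbb{HP}^n$\\
Octonionic, of dimension $16$ & $\mathbb{OP}^2$\\
Conformal, of indefinite signature $(p,q)$ with $p+q\geq3$ & $\bS^p\times\bS^q$, with $p,q$ even\\\hline
\end{tabular}
\end{center}
\end{cor}

There are two situations in which one of the hypotheses is automatic.

\begin{cor}
Let $M$ be a compact simply connected smooth quaternionic manifold of dimension $4n\geq8$ with $\chi(M)\neq0$. Then either the group of quaternionic automorphisms of $M$ is compact, or $M\cong\mathbb{HP}^n$.
\end{cor}

\begin{proof}
A quaternionic structure is torsion-free by definition, so its twistor space is a complex manifold \cite{Sa}. The structure is recovered from the family of real twistor lines \cite{PP}, and is therefore analytic. Now apply Corollary \ref{cor:ppg}.
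\end{proof}

\begin{cor}
Let $M$ be a compact simply connected $4$-manifold with an analytic conformal structure of signature $(2,2)$. If the conformal group is non-compact, and in particular if it is essential, then $M$ is the standard $\bS^2\times\bS^2$.
\end{cor}

\begin{proof}
We have $\chi(M)=2+b_2(M)>0$. A compact group preserves a metric in the conformal class by averaging, so it is not essential.
\end{proof}

\subsection{Examples with vanishing Euler characteristic}\label{ss:examples}

The counterexamples of Frances \cite{Fr2} live on Hopf manifolds. We remove the fundamental group of a Hopf manifold by twisting with a circle bundle, in the spirit of Joyce's hypercomplex examples \cite{Jo}. The metric on the total space is a variant of the Riemann extension of Patterson and Walker \cite{PW}.

On $\bS^3\subset\bC^2$, consider the forms
\[
\theta:=w_1\rd w_2-w_2\rd w_1,\qquad\alpha:=\operatorname{Im}(\bar w_1\rd w_1+\bar w_2\rd w_2).
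\]
Then $(\operatorname{Re}\theta,\operatorname{Im}\theta,\alpha)$ is a coframe. The flow $w\mapsto e^{it}w$ preserves $\alpha$ and multiplies $\theta$ by $e^{2it}$. On its generator we have $\alpha=1$ and $\theta=0$.

\begin{thm}\label{thm:example}
For all $p,q\geq3$, the manifold $\bS^3\times\bS^{p+q-3}$ carries a non-flat analytic conformal structure of signature $(p,q)$ with an essential conformal flow.
\end{thm}

\begin{proof}
Let $\bR$ act on $\bS^3\times\bigl((\bC\oplus\bR^{p-2,q-2})\smallsetminus\{0\}\bigr)$ by
\[
t\cdot(w,y,z):=(e^{it}w,\ e^{(2+2i)t}y,\ e^tz).
\]
Each orbit meets the set where $(y,z)$ has euclidean norm one exactly once, and does so transversally. The quotient is therefore $M=\bS^3\times\bS^{p+q-3}$. The forms
\[
\theta,\qquad\mu:=\rd y-(2+2i)y\,\alpha,\qquad\nu:=\rd z-z\,\alpha
\]
have $p+q$ independent real components, all of which vanish on the orbits. The action multiplies them by $e^{2it}$, $e^{(2+2i)t}$ and $e^t$ respectively. Hence it multiplies the symmetric tensor
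\[
g:=\operatorname{Re}(\mu\,\bar\theta)+\langle\nu,\nu\rangle
\]
by $e^{2t}$, and $g$ defines an analytic conformal structure of signature $(p,q)$ on $M$.

Since $p,q\geq3$, we may write $z=(z_+,z_-,z')$ with $\langle z,z\rangle=2z_+z_-+\langle z',z'\rangle$. The flow
\[
\varphi_t(w,y,z_+,z_-,z'):=(w,\ e^{2t}y,\ z_+,\ e^{2t}z_-,\ e^tz')
\]
commutes with the $\bR$-action and multiplies $g$ by $e^{2t}$, so it descends to a conformal flow on $M$. It fixes $x_+:=[w,0,1,0,0]$, where its conformal factor is $e^{2t}$. It is therefore essential.

Suppose that $M$ were flat, so that it covers the quadric $G/P$. The flow would then be induced by an element $\xi$ of the isotropy algebra $\fp$ at $x_+$. The eigenvalues of $\xi$ on $\fg/\fp$ lie in $\{0,1,2\}$, so its elliptic part vanishes by Lemma \ref{lem:faithful}. Every orbit of such a flow on $G/P$ converges to a fixed point. However,
\[
\varphi_t[w,0,0,1,0]=[e^{-2it}w,0,0,1,0]
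\]
is a non-constant periodic orbit. Hence $M$ is not flat.
\end{proof}

\begin{expl}
The same twist gives examples in projective differential geometry. For $k\geq3$, the action $t\cdot(w,z)=(e^{it}w,e^tz)$ makes $\bS^3\times(\bR^k\smallsetminus\{0\})$ into a principal $\bR$-bundle over $M=\bS^3\times\bS^{k-1}$, with connection form $\alpha$. The forms $(\theta,\nu)$ identify $TM$ with an associated bundle, so $M$ inherits an analytic linear connection. Its projective structure is preserved by the non-trivial action of $\mathrm{SL}(k,\bR)$ on the variable $z$, and so has non-compact automorphism group. It is not flat, since $M$ is compact and simply connected but is not a sphere.
\end{expl}

\begin{rmk}
The preprint \cite{Glue}, which predates \cite{Fr2}, proposes non-flat essential conformal structures obtained by gluing two copies of the tangent bundle of $\mathbb{CP}^n$ or $\mathbb{HP}^n$. The resulting manifolds would be analytic and simply connected, with non-zero Euler characteristic. That construction is thus ruled out by Corollary \ref{cor:FO}.
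\end{rmk}

\end{document}
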